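\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cur}{Cur}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Simple graded Lie superalgebras]{Classification of simple $\Z$-graded Lie superalgebras of linear growth}
\author{Claude}
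\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a graded simple $\Z$-graded complex Lie superalgebra whose components have bounded dimension, or only bounded average dimension. We prove that $\g$ is finite dimensional, a twisted loop algebra, an algebra of vector fields in one even variable, or a twisted superconformal algebra. This is the super analogue of Mathieu's theorem in growth one. No Virasoro subalgebra is assumed. The main step shows that simple bounded modules over an arbitrary finitely generated $\Z$-graded Lie superalgebra with finite dimensional components are realized by differential operators.
\end{abstract}
\maketitle

\noindent{\em Keywords:} graded Lie superalgebra, bounded module, growth, superconformal algebra, Lie conformal superalgebra

\vskip 5pt
\noindent{\em 2020 Math. Subj. Class.:} 17B10, 17B65, 17B66, 17B68, 17B70

\section{Introduction}

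The symbols $\Z$, $\N$ and $\bC$ stand for the integers, the positive integers and the complex numbers. A {\em graded} space is a direct sum $V=\oplus_{n\in\Z}V_n$ of finite dimensional superspaces. It is {\em bounded} if $\sup_n\dim V_n<\infty$, and it has {\em linear growth} if, more generally,
$$\liminf_{n\to\infty}\frac1n\sum_{|i|\le n}\dim V_i<\infty .$$
It is {\em two-sided} if the set $\{n\mid V_n\ne0\}$ is bounded neither above nor below. A graded Lie superalgebra is {\em graded simple} if it is not abelian and has no nonzero proper graded ideal.

Bounded modules over Lie algebras of vector fields are now well understood. The simple ones were determined by O. Mathieu \cite{M3} for the Virasoro algebra, by Y. Billig and V. Futorny \cite{BF} for vector fields on a torus, and by Y. Xue and R. L\"u \cite{XL} for vector fields on $\bC^n$. The last result led to the classification of all simple weight modules with finite multiplicities in \cite{GS}. In each case boundedness forces the algebra to act through matrices over a Weyl algebra. In each case the proof uses explicit identities in the enveloping algebra, so the algebra has to be known in advance.

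For the adjoint module the question becomes that of classifying the algebras themselves. Mathieu showed, first for growth one \cite{M1} and then for polynomial growth \cite{M2}, that a graded simple Lie algebra is finite dimensional, a twisted loop algebra, of Cartan type, or the Witt algebra. The super analogue has been conjectural since the 1980s; see \cite{KL} and the account in \cite{LS}. It is known under additional structural hypotheses: for gradings bounded on one side \cite{K2}, for algebras with a Cartan matrix \cite{HS}, and for algebras spanned by finitely many local fields \cite{FK}. The corresponding problem for bounded Jordan superalgebras was solved by V. Kac, C. Mart\'inez and E. Zelmanov \cite{KMZ}. The closest result is the recent proof by H. Chen, M. Liu and Y. Yang \cite{CLY} of the Kac--van de Leur conjecture on superconformal algebras (see \cite{KL,MMZ}). There the algebra is assumed to contain the centerless Virasoro algebra and to be a bounded weight module over it, and the classification passes through finite Lie conformal superalgebras.

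Here we settle the case of linear growth with no structural hypothesis.

Let $R=\oplus_{\bar n\in\Z/N\Z}R_{\bar n}$ be a Lie conformal superalgebra graded by $\Z/N\Z$. Write $a(n)$ for the class of $a\in R_{\bar n}$ modulo $(\partial+n)R_{\bar n}$. Then
\begin{equation}\label{LR}
\cL(R)=\bigoplus_{n\in\Z}R_{\bar n}/(\partial+n)R_{\bar n},\qquad [a(m),b(n)]=[a_{\,m}\,b](m+n),
\end{equation}
is a Lie superalgebra. Here $[a_{\,m}\,b]$ is the value of $[a_\lambda b]$ at $\lambda=m$. Our main theorem is the following.

\begin{theorem}\label{main}
Every graded simple Lie superalgebra $\g$ of linear growth is isomorphic, as a graded algebra, to one of the following:
\begin{itemize}
\item[(a)] a finite dimensional simple Lie superalgebra with a $\Z$-grading;
\item[(b)] a twisted loop algebra $\oplus_{n\in\Z}\fs_{\bar n}\otimes t^n$, where $\fs$ is a finite dimensional simple Lie superalgebra with a $\Z/N\Z$-grading;
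\item[(c)] the sum of the components of a $\Z$-grading, bounded on one side, of one of the algebras of formal vector fields
$$W(1,k),\quad S(1,k)\ (k\ge2),\quad K(1,k),\quad E(1,6);$$
\item[(d)] a twisted superconformal algebra, that is, the quotient of $\cL(R)$ by its center, where $R$ is one of the Lie conformal superalgebras
$$W_k,\quad S_{k,a}\ (k\ge2),\quad \tilde S_k\ (k\ge2\text{ even}),\quad K_k\ (k\ne4),\quad K_4',\quad CK_6$$
with a $\Z/N\Z$-grading.
\end{itemize}
\end{theorem}

We do not discuss isomorphisms between members of the list. Two-sided algebras of faster polynomial growth, which are expected not to exist, are not covered.

Theorem \ref{main} is deduced from a theorem on modules. A graded $\g$ module $L$ is called {\em polynomial} if there are $N\in\N$ and superspaces $V_{\bar n}$, $\bar n\in\Z/N\Z$, such that $L_n=V_{\bar n}\otimes t^n$ and
\begin{equation}\label{poly}
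x(v\otimes t^n)=P_{x,\bar n}(n)v\otimes t^{m+n},\qquad x\in\g_m,\ v\in V_{\bar n},
\end{equation}
where each $P_{x,\bar n}$ is a polynomial with values in $\Hom(V_{\bar n},V_{\bar m+\bar n})$. Thus $\g$ acts by matrix differential operators in $t$, as it does on the tensor modules of \cite{XL}.

\begin{theorem}\label{mod}
Let $\g$ be any finitely generated graded Lie superalgebra, and let $M$ be an infinite dimensional simple graded $\g$ module of linear growth. There is a polynomial module $L$ with the following properties.
\begin{itemize}
\item[(a)] $M$ is a graded subquotient of $L$. In particular $M$ is bounded.
\item[(b)] If $M$ is two-sided, then $\dim M_n=\dim L_n$ for all but finitely many $n$.
\item[(c)] If $\g$ is two-sided and acts faithfully on $M$, then the degrees of the polynomials $P_{x,\bar n}$ are bounded independently of $x$.
\end{itemize}
\end{theorem}

Two ideas in the proofs are borrowed. Interpolating a bounded module through its traces is the idea behind Mathieu's coherent families \cite{M4}. Comparing brackets outside finitely many degrees is close to the use of germs in \cite{IM}. The results of \cite{M1,M2,CLY} are not used, so we also obtain a new proof of Mathieu's theorem for Lie algebras of linear growth.

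Section 2 records the known results that we need and shows that a simple graded module is controlled by finitely many matrices. In Section 3 we prove Theorem \ref{mod}: a recurrence argument makes a limit of shifts of $M$ periodic up to a field automorphism, and this forces all traces to be polynomial. In Section 4 we show that a graded simple algebra of linear growth is finitely generated, and we apply Theorem \ref{mod} to its adjoint module.

\section{Notation and preliminaries}

Subalgebras, ideals and modules are always compatible with parity. An element is {\em homogeneous} if it has a definite degree and a definite parity. For a subalgebra $\fb$ of a Lie superalgebra $\mathfrak a$ we use the standard filtration (see \cite{G})
\begin{equation}\label{filt}
\fb^{(0)}=\fb,\qquad \fb^{(j+1)}=\{x\in\fb^{(j)}\mid [x,\mathfrak a]\subset\fb^{(j)}\}.
\end{equation}
It satisfies $[\fb^{(i)},\fb^{(j)}]\subset\fb^{(i+j)}$, and $\cap_j\fb^{(j)}$ is an ideal of $\mathfrak a$.

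A {\em Lie conformal superalgebra} is a $\bC[\partial]$ supermodule $R$ with an even bilinear map $(a,b)\mapsto[a_\lambda b]\in R[\lambda]$ such that
\begin{gather*}
[\partial a_\lambda b]=-\lambda[a_\lambda b],\qquad [a_\lambda\partial b]=(\lambda+\partial)[a_\lambda b],\\
[a_\lambda b]=-(-1)^{|a||b|}[b_{-\lambda-\partial}a],\\
[a_\lambda[b_\mu c]]=[[a_\lambda b]_{\lambda+\mu}c]+(-1)^{|a||b|}[b_\mu[a_\lambda c]].
\end{gather*}
It is {\em finite} if it is finitely generated over $\bC[\partial]$. The components of a $\Z/N\Z$-grading are required to be $\bC[\partial]$ submodules. The current algebra of a Lie superalgebra $\fs$ is $\Cur\fs=\bC[\partial]\otimes\fs$, with $[a_\lambda b]=[a,b]$ for $a,b\in\fs$.

We use three classification theorems, in the following form.

\begin{lemma}\label{known}
{\rm (1)} \cite{K1} The dimension of a finite dimensional simple Lie superalgebra is bounded in terms of the rank of the semisimple quotient of its even part.

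{\rm (2)} \cite{K2} An infinite dimensional simple linearly compact Lie superalgebra $S$ is one of the algebras of formal vector fields in Kac's list. Let $m\ge1$ be its number of even variables, and let $\fb$ be the open subalgebra of fields vanishing at the origin. Then $\dim S/\fb^{(j)}$ grows like $j^m$. The algebras with $m=1$ are those in Theorem \ref{main}(c).

{\rm (3)} \cite{FK} A finite simple Lie conformal superalgebra is either $\Cur\fs$, with $\fs$ finite dimensional and simple, or one of those in Theorem \ref{main}(d).
\end{lemma}

We also need some standard facts on traces. All fields contain $\bC$, and $\nu$ is an indeterminate.

\begin{lemma}\label{traces}
Let $A$ be a finitely generated unital $\bC$-algebra, and consider its representations of a fixed dimension $r$ over fields.
\begin{itemize}
\item[(1)] There are $a_1,\dots,a_s\in A$ such that each $\tr a$, $a\in A$, is a polynomial in $\tr a_1,\dots,\tr a_s$. The polynomial does not depend on the representation.
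\item[(2)] Suppose that the traces of a representation lie in a subalgebra $\cT$ of the field, and let $\psi$ be a $\bC$-algebra homomorphism from $\cT$ to an algebraically closed field. Then $\psi\circ\tr$ is the trace of a semisimple representation of dimension $r$.
\item[(3)] A representation is absolutely simple if and only if the form $\tr(ab)$ has rank $r^2$. It is then determined by its trace.
\item[(4)] A simple representation over $\overline{\bC(\nu)}$ with traces in $\bC[\nu]$ is defined over $\bC(\nu)$, and the image of $A\otimes\bC[\nu]$ is a finitely generated $\bC[\nu]$ module.
\end{itemize}
\end{lemma}
\begin{proof}
Traces generate the invariants of the representation scheme, and geometric points of the quotient correspond to semisimple representations \cite{P1,P2}. With Burnside's theorem this gives (1)--(3). In (4), choose $b_1,\dots,b_{r^2}\in A$ whose images form a basis of the matrix algebra. The image of $A$ lies in the $\bC[\nu]$-span of the dual basis for the trace form. Hence its $\bC(\nu)$-span is a central simple algebra of dimension $r^2$, which splits by Tsen's theorem.
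\end{proof}

Now let $\g$ be a graded Lie superalgebra generated by $\oplus_{|m|\le d}\g_m$, where $d\in\N$. Let $U$ be obtained from $U(\g)$ by adjoining an element $\epsilon$ of degree $0$ with $\epsilon^2=1$ and $\epsilon x=(-1)^{|x|}x\epsilon$. Graded $\g$ modules are the same as $\Z$-graded $U$ modules, with $\epsilon$ acting as the parity operator. We write $U_m$ for the component of degree $m$. We write $U^{\le k}$ for the span of the elements $\epsilon^ex_1\cdots x_l$ with $l\le k$, $e\in\{0,1\}$ and $x_i\in\g$ of arbitrary degrees.

A {\em window} is a finite set $J$ of at least $2d$ consecutive integers. Let $A_J$ be the algebra of matrices $(u_{ij})_{i,j\in J}$ with $u_{ij}\in U_{i-j}$. For a graded module $M$, the truncation $M_J=\oplus_{j\in J}M_j$ is an $A_J$ module. We identify $A_{n+J}$ with $A_J$.

\begin{lemma}\label{window}
Let $J$ be a window. Modules may be taken over any field.
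\begin{itemize}
\item[(1)] The algebra $A_J$ is finitely generated.
\item[(2)] Let $M$ be a simple graded module with $M_J\ne0$. Then $M_J$ is simple and determines $M$. If $L$ is a graded module with $L_J\cong M_J$, then $M$ is a subquotient of $L$.
\item[(3)] For each $i\in\Z$ there is a constant $c_i$ such that $\dim M_{n+i}\le c_i\dim M_{n+J}$ whenever $M$ is simple and $M_{n+J}\ne0$.
\item[(4)] A module generated by a homogeneous vector cannot have $d$ consecutive zero components between two nonzero ones.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The algebra $U(\g)$ is spanned by words whose letters are homogeneous elements of degree between $-d$ and $d$. The bracket of a letter of positive degree with a letter of nonpositive degree is again a letter. So, up to sign and modulo shorter words, we may shuffle these two kinds of letters in any way.

Take a word of degree $i-j$, with $i,j\in J$, and read it from the right as a path from $j$ to $i$. As long as letters of both kinds remain, one of the two available steps stays in $J$, because $|J|\ge2d$. When only one kind remains, the path moves monotonically to $i$. By induction on length, $U_{i-j}$ is spanned by paths inside $J$ and their products with $\epsilon$. Hence $A_J$ is generated by the matrices with a single nonzero entry, equal to $1$, $\epsilon$ or a letter.

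(2) This is the usual property of truncation by an idempotent. The module $M$ is the quotient of the graded module induced from $M_J$ by its largest graded submodule vanishing on $J$.

(3) Shuffling also gives $U_m=\sum_{a=1}^d\g_aU_{m-a}$ for $m>0$. Since $M_{n+J}$ generates $M$, we get $M_{n+i}=\sum_{a=1}^d\g_aM_{n+i-a}$ for $i>\max J$. There is a similar formula for $i<\min J$, and induction gives the bound.

(4) Such a gap would split the module into the direct sum of the parts on its two sides.
\end{proof}

\section{Simple graded modules of linear growth}

Throughout this section $\g$, $d$ and $U$ are as above, and $M$ is an infinite dimensional simple graded $\g$ module of linear growth. We put $J=\{0,\dots,2d-1\}$.

For an ultrafilter $\omega$ on $\Z$, let $\K=\bC^\Z/\omega$ be the ultrapower, which is an algebraically closed field. Let $\cM_i$ be the ultraproduct of the spaces $M_{n+i}$, $n\in\Z$. Then $\cM=\oplus_{i\in\Z}\cM_i$ is a $U\otimes\K$ module.

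\begin{lemma}\label{recur}
The ultrafilter can be chosen so that the following holds. All $\cM_i$ are finite dimensional, $\cM$ is a simple graded module, and $\cM_J\ne0$. Moreover there are $N\in\N$ and $\sigma\in{\rm Aut}(\K/\bC)$ such that applying $\sigma$ to the matrices of $\cM$ gives a module isomorphic to the shift $\oplus_i\cM_{i+N}$.
\end{lemma}
\begin{proof}
Choose $C$ and $n_k\to\infty$ with $\sum_{|i|\le n_k}\dim M_i\le Cn_k$. For $Y\subset\Z$, let $\mu(Y)$ be the limit of $|Y\cap[-n_k,n_k]|/(2n_k+1)$ along a fixed nonprincipal ultrafilter on $\N$. Then $\mu$ is finitely additive and translation invariant, and $\mu\{n\mid\dim M_n>r\}\le C/r$ for all $r>0$. By Lemma \ref{window}(4), $M_{n+J}\ne0$ for all $n$ in a half-line, a set of measure $1/2$. So there is $r\in\N$ for which $Y=\{n\mid\dim M_{n+J}=r\}$ has positive measure.

For $n\in Y$ choose a basis of $M_{n+J}$. By Lemma \ref{window}(1), this gives a point $x_n$ of the affine variety of $r$-dimensional representations of $A_J$. Let $Z$ be minimal among the Zariski closed subsets for which
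$$Y_Z=\{n\in Y\mid x_n\in Z\}$$
has positive measure. The translates of $Y_Z$ cannot all have pairwise intersections of measure zero. Hence $Y'=Y_Z\cap(Y_Z-N)$ has positive measure for some $N\in\N$. Choose $\omega$ so that it contains $Y'$ and the complement of every set of measure zero.

We have $\dim\cM_J=r$, and all $\cM_i$ are finite dimensional by Lemma \ref{window}(3). Let $J'\supset J$ be a window and $r'=\dim\cM_{J'}$. For $\omega$-almost all $n$ the module $M_{n+J'}$ is simple of dimension $r'$. So the words of length at most $r'^2$ in the generators of $A_{J'}$ span all its linear endomorphisms. The same then holds for $\cM_{J'}$. As $J'$ is arbitrary, $\cM$ is simple.

Let $f$ be a complex polynomial that does not vanish identically on $Z$. By minimality, $\{n\in Y_Z\mid f(x_n)=0\}$ has measure zero, and so does its translate by $-N$. Thus each of the two $\K$-points $(x_n)_n$ and $(x_{n+N})_n$ satisfies exactly the complex polynomial equations that hold on $Z$. Since $\K$ is algebraically closed, some $\sigma\in{\rm Aut}(\K/\bC)$ carries the first point to the second. The last assertion now follows from Lemma \ref{window}(2).
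\end{proof}

For $u\in U_0$ and $i\in\Z$ put $\tau_u(i)=\tr(u|\cM_i)\in\K$. By Lemma \ref{recur},
\begin{equation}\label{shift}
\tau_u(i+N)=\sigma(\tau_u(i)).
\end{equation}
Let $\K_0$ be the field generated over $\bC$ by the $\tau_u(i)$ with $i\in J$. It is finitely generated by Lemma \ref{traces}(1). An automorphism of $\K$ over $\K_0$ preserves the isomorphism class of $\cM_J$, hence that of $\cM$. So $\K_0$ contains $\tau_u(i)$ for every $i\in\Z$, and $\sigma(\K_0)=\K_0$.

A function on $\Z$ is a {\em quasi-polynomial} if it is polynomial on each residue class modulo some positive integer. Let $U'\subset U_0$ be the subalgebra generated by $\g_0$ and $\epsilon$.

\begin{lemma}\label{base}
For $u\in U'$, the function $\tau_u$ is a quasi-polynomial.
\end{lemma}
\begin{proof}
Let $\fl$ be the even part of $\g_0$, and let $\fr$ be its solvable radical. Take a simple $\fl\otimes\K$ submodule $E$ of some $\cM_i$. Then $\fr$ acts on $E$ by a linear form $\chi:\fr\to\K$, and $E$ has a basis in which a Levi subalgebra acts by complex matrices. Put $B=\bC[\chi(\fr)]$, and let $E_B$ be the $B$-span of this basis.

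The algebra $U$ is a union of finite dimensional $\ad\fl$-stable subspaces $X$. Each $XE_B$ is an $\fl$-stable finitely generated $B$ module. Since $U'$ is a finitely generated right $U(\fl)$ module, $U'XE_B$ is also finitely generated over $B$. These modules span $\cM=UE$. Hence the eigenvalues of $u\in U'$ on $\cM$ are integral over $B$, and so is $\tau_u(i)$.

For $z\in\fr$, $w\in U$ and $v\in E$ we have $(z-\chi(z))wv=[z,w]v$. So all eigenvalues of $z$ on $\cM$ lie in $\chi(z)+\bC$. By Lemma \ref{recur}, $\sigma(\chi(z))$ is such an eigenvalue. Therefore $\delta=\sigma\circ\chi-\chi$ takes values in $\bC$.

Let $Q$ be the fraction field of $B$, and let $Q'$ be its algebraic closure in the finitely generated field $\K_0Q$. Then $Q'/Q$ is finite, both fields are preserved by $\sigma$, and $\tau_u(i)\in Q'$. If $\delta=0$, then $\sigma$ fixes $Q$ and has finite order on $Q'$, so $\tau_u$ is periodic.

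Suppose that $\delta\ne0$. Put $F=\bC(\chi(\ker\delta))$, and put $y=\chi(z)$ for some $z$ with $\delta(z)=1$. Then $\sigma$ fixes $F$ and $\sigma(y)=y+1$. So $y$ is transcendental over $F$, and $B\subset F[y]\subset F(y)=Q$. Let $F'$ be the algebraic closure of $F$ in $Q'$. Some power $\sigma^p$ fixes $F'$. The set of branch points of $Q'/F'(y)$ on the affine line is finite and invariant under translation by $p$, hence empty. In characteristic zero the affine line is geometrically simply connected, so $Q'=F'(y)$. By integrality $\tau_u(i)\in F'[y]$. The lemma follows from \eqref{shift}.
\end{proof}

\begin{lemma}\label{polytr}
After replacing $(\sigma,N)$ by $(\sigma^p,pN)$ for a suitable $p\in\N$, every $\tau_u$ is polynomial on each residue class modulo $N$. For each $k$ there is a number $b(k)$ which bounds the degrees of these polynomials for all $u\in U_0\cap U^{\le k}$.
\end{lemma}
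\begin{proof}
We first show, by induction on $k$, that the $\tau_u$ with $u\in U_0\cap U^{\le k}$ are quasi-polynomials of bounded degree. On the finite dimensional space $U'\cap U^{\le k}$ this is Lemma \ref{base}, which also covers $k=0$. Modulo this space and $U^{\le k-1}$, it remains to treat $u=\epsilon^exw$, where $x\in\g_m$ is homogeneous, $m\ne0$, and $w$ is a product of $k-1$ homogeneous elements of $\g$. We have
$$\tr(\epsilon^exw|\cM_i)=\tr(w\epsilon^ex|\cM_{i-m}),\qquad w\epsilon^ex=\pm u+u',$$
with $u'\in U_0\cap U^{\le k-1}$. Thus
$$\tau_u(i)\mp\tau_u(i-m)=\tau_{u'}(i-m).$$
So $\tau_u(i)-\tau_u(i-2m)$ is a quasi-polynomial of degree at most $b(k-1)$. Hence $\tau_u$ is a quasi-polynomial of degree at most $b(k-1)+1$.

It remains to find a common period. Replace $\sigma$ by a power so that $j\mapsto\sigma^j(a)$ is polynomial for each of finitely many traces $a$ that generate $\K_0$. The elements with this property form a $\bC$-algebra. So for any $u$ and $i$ the function $j\mapsto\sigma^j(\tau_u(i))=\tau_u(i+jN)$ is rational. A rational function which is a quasi-polynomial is a polynomial.
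\end{proof}

Fix this $N$, and put $I=\{0,\dots,N+2d-1\}$. Consecutive windows $I+(k-1)N$ and $I+kN$ overlap in $J+kN$, where $\cM$ is nonzero. Theorem \ref{mod} is not affected by a shift of the grading of $M$.

\begin{lemma}\label{generic}
After a shift of the grading of $M$, there is a graded module $\cV$ over $U\otimes\bC(\nu)$ with the following properties.
\begin{itemize}
\item[(1)] Every nonzero truncation of $\cV$ to a window is absolutely simple, and $\dim\cV_i=\dim\cM_i$ for all $i$.
\item[(2)] For $u\in U_0\cap U^{\le k}$, the trace $\tr(u|\cV_i)$ is a polynomial in $\nu$ of degree at most $b(k)$. For $i\in I$, its value at $\nu=0$ is $\tr(u|M_i)$.
\item[(3)] There is an additive bijection $T:\cV\to\cV$ of degree $N$ which commutes with $U$ and satisfies $T(f(\nu)v)=f(\nu+N)Tv$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\cT\subset\K$ be the $\bC$-algebra generated by all $\tau_u(i)$. By Lemma \ref{traces}(1) and \eqref{shift}, it is generated by the $\sigma$-orbits of finitely many traces on $\cM_I$. Each orbit spans a finite dimensional space by Lemma \ref{polytr}. So $\cT$ is finitely generated, hence finitely presented.

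Represent its generators by sequences indexed by $\Z$. For $\omega$-almost all $n$, the $n$-th terms satisfy the relations and define a homomorphism $\phi:\cT\to\bC$. We may also require that $\dim M_{n+I}=\dim\cM_I$ and that
$$\phi(\tr(a|\cM_I))=\tr(a|M_{n+I})$$
for the finitely many $a$ of Lemma \ref{traces}(1). This equality then holds for all $a\in A_I$. Fix such an $n$, and shift the grading of $M$ so that $n=0$.

Define a homomorphism $\psi:\cT\to\bC[\nu]$ by $\psi(a)(jN)=\phi(\sigma^ja)$ for all $j\in\Z$. Then
\begin{equation}\label{psi}
\psi(\sigma a)(\nu)=\psi(a)(\nu+N).
\end{equation}
Put $I_s=\cup_{|k|\le s}(I+kN)$. By Lemma \ref{traces}(2), $\psi$ carries the trace of $\cM_{I_s}$ to the trace of a semisimple $A_{I_s}$ module $\cV^s$ over $\overline{\bC(\nu)}$. The trace of its truncation to $I+kN$ specializes at $\nu=-kN$ to the trace of $M_I$. So this truncation is simple by Lemma \ref{traces}(3). Consecutive truncations have nonzero overlap, so $\cV^s$ is simple.

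By Lemma \ref{traces}(4), $\cV^s$ is defined over $\bC(\nu)$. By Lemma \ref{traces}(3), it is the truncation of $\cV^{s+1}$. The union $\cV$ of these modules is a graded module with $\tr(u|\cV_i)=\psi(\tau_u(i))$. This gives (1) and (2). By \eqref{shift} and \eqref{psi}, the twist of $\cV$ by $\nu\mapsto\nu+N$ has the same traces as the shift of $\cV$ by $N$. They are isomorphic by Lemma \ref{window}(2), which gives (3).
\end{proof}

The next lemma removes the denominators.

\begin{lemma}\label{lattice}
After multiplying $T$ by a suitable nonzero rational function, there are $\bC[\nu]$-lattices $\Lambda_i\subset\cV_i$ such that $\Lambda=\oplus_i\Lambda_i$ is $U$-stable and $T\Lambda_i=\Lambda_{i+N}$.
\end{lemma}
\begin{proof}
Choose lattices $E_i\subset\cV_i$ for $0\le i<N$, and put $E_{i+kN}=T^kE_i$. For $z\in\bC$, let $C_z$ be the localization of $\bC[\nu]$ at $\nu=z$. Call a pair $(k,z)$ {\em good} if the image of $A_I\otimes C_z$ on $\cV_{I+kN}$ is the full endomorphism ring of $C_zE_{I+kN}$. Since $A_I$ is finitely generated and $\cV_I$ is absolutely simple, $(0,z)$ is good for all $z$ outside a finite set $\Sigma$. Applying $T^k$, we see that $(k,z)$ is good whenever $z+kN\notin\Sigma$.

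If $z\notin\Sigma+N\Z$, then $\oplus_iC_zE_i$ is $U$-stable, since any two degrees at distance at most $d$ lie in a common window $I+kN$. In this case put $\Lambda^z_i=C_zE_i$.

Now let $z$ run through representatives of the finitely many classes of $\Sigma+N\Z$ modulo $N\Z$. Put $\Lambda^z=C_zUv$ for a nonzero homogeneous $v\in\cV$. By Lemma \ref{traces}(4), its components are $C_z$-lattices. If $(k,z)$ is good, then
$$\Lambda^z_{I+kN}=(\nu-z)^aC_zE_{I+kN}$$
for some $a\in\Z$. Because the windows overlap, $a$ has a constant value $a_+(z)$ for $k\gg0$ and a constant value $a_-(z)$ for $k\ll0$.

Replace $T$ by $\prod_z(\nu-z)^{a_+(z)-a_-(z)}\,T$, and redefine $E_{i+kN}=T^kE_i$ for $0\le i<N$. For each representative $z$, this multiplies $C_zE_{i+kN}$ by $(\nu-z)^{a_+(z)-a_-(z)}$ if $k>0$, and leaves it unchanged if $k\le0$. Nothing changes at the points outside $\Sigma+N\Z$. After rescaling $\Lambda^z$, we therefore have $\Lambda^z_i=C_zE_i$ for $|i|\gg0$. Put $\Lambda^{z-kN}=T^k\Lambda^z$ for all $k\in\Z$.

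We now have a $U$-stable family of local lattices at every point of $\bC$, and these families are permuted by $T$. For fixed $i$, the equality $\Lambda_i^z=C_zE_i$ holds for all but finitely many $z\in\bC$. So $\Lambda_i=\cap_z\Lambda_i^z$ is a lattice, and it has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mod}]
Choose homogeneous bases of $\Lambda_0,\dots,\Lambda_{N-1}$, and transport them to all degrees by $T$. In these bases, $x\in\g_m$ acts on $\Lambda_n$ by a matrix $P_{x,\bar n}(\nu+n)$, where the polynomial $P_{x,\bar n}$ depends only on $x$ and on $n$ modulo $N$. Hence $L=\Lambda/\nu\Lambda$ is a polynomial module.

(a) By Lemma \ref{generic}(2), $L_I$ and $M_I$ have the same trace, so they are isomorphic. Apply Lemma \ref{window}(2).

(b) The module $L_{I+kN}$ is the specialization of $\Lambda_I$ at $\nu=kN$. By Lemma \ref{traces}(3), it is simple for all but finitely many $k$. If $M$ is two-sided, its subquotient $M_{I+kN}$ is nonzero for every $k$, by Lemma \ref{window}(4). This gives (b).

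(c) By Lemma \ref{generic}(1), $U_{j-i}$ spans $\Hom(\cV_i,\cV_j)$ over $\bC(\nu)$. Using $T$, we find a number $k_0$ with the following property. If $|i-j|\le N+2d$, then every matrix unit in $\Hom(\Lambda_i,\Lambda_j)$ has a nonzero $\bC[\nu]$-multiple of the form
\begin{equation}\label{units}
\sum_sq_s(\nu)u_s,\qquad q_s\in\bC[\nu],\quad\deg q_s\le k_0,\quad u_s\in U_{j-i}\cap U^{\le k_0}.
\end{equation}

Let $x\in\g_m$, and let $f$ be a nonzero entry of the matrix of $x$ on $\Lambda_i$. Since $\g$ is two-sided and generated in degrees between $-d$ and $d$, every integer is within $2d$ of its support. So there is $0\ne y\in\g_{m'}$ with $|m+m'|\le2d$. By faithfulness and periodicity, the matrix of $y$ on some $\Lambda_j$ with $0\le j-(i+m)<N$ has a nonzero entry $g$. Consider a composition
$$\Lambda_i\xrightarrow{\ x\ }\Lambda_{i+m}\longrightarrow\Lambda_j\xrightarrow{\ y\ }\Lambda_{j+m'}\longrightarrow\Lambda_i$$
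in which the unlabelled maps are of the form \eqref{units}. For suitable matrix units, its trace is $fg$ times a nonzero polynomial. By Lemma \ref{generic}(2), this trace has degree at most $2k_0+b(2k_0+2)$. As $g$ is a nonzero polynomial, the same number bounds $\deg f$.
\end{proof}

\section{Simple graded Lie superalgebras of linear growth}

We begin with gradings that are bounded on one side.

\begin{lemma}\label{oneside}
Let $\g$ be graded simple, of linear growth, and not two-sided. Then $\g$ is as in Theorem \ref{main}(a) or (c).
\end{lemma}
\begin{proof}
Reversing the grading if necessary, assume that $\g_n=0$ for $n<-e$, where $e\in\N$. The Lie superalgebra $S=\prod_n\g_n$ is linearly compact. The lowest components of the elements of a nonzero closed ideal span a nonzero graded ideal of $\g$, hence all of $\g$. So the closed ideal is $S$, and $S$ is simple. This settles the finite dimensional case.

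Otherwise let $\fb$ be as in Lemma \ref{known}(2). It contains $\prod_{n\ge a}\g_n$ for some $a$, so $\fb^{(j)}$ contains $\prod_{n\ge a+je}\g_n$. Linear growth gives $\liminf_j\frac1j\dim S/\fb^{(j)}<\infty$. Thus $S$ has one even variable.
\end{proof}

To apply Theorem \ref{mod} we need finite generation.

\begin{lemma}\label{perfect}
Let $\g$ be graded simple and infinite dimensional. There are graded subalgebras $0\ne\mathfrak p\subset\fk$ of $\g$ such that $\fk$ is finitely generated, $\mathfrak p=[\mathfrak p,\mathfrak p]$, and $\mathfrak p$ annihilates every finite dimensional graded subquotient of the $\fk$ module $\g$.
\end{lemma}
\begin{proof}
Suppose first that every even element of $\g_0$ acts nilpotently on every $\g_n$. Take a homogeneous $x\ne0$. The ideal generated by $x$ is $\g=[\g,\g]$. So there is a finitely generated graded subalgebra $\fk\ni x$ in which the ideal $\mathfrak p$ generated by $x$ satisfies $x\in[\mathfrak p,\mathfrak p]$. Then $\mathfrak p=[\mathfrak p,\mathfrak p]$. On a finite dimensional graded subquotient of $\g$, every homogeneous element of $\fk$ acts nilpotently. (For odd $y\in\fk_0$, use $2y^2=[y,y]$.) By Jacobson's theorem on weakly closed sets \cite[Chapter II]{J}, these operators generate a nilpotent associative algebra. Hence $\mathfrak p$ acts as zero.

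Now suppose that some even $h\in\g_0$ has a nonzero eigenvalue. Let $\g=\g^0\oplus\g^1$ be the Fitting decomposition, so that $\ad h$ is nilpotent on each $\g^0_n$ and invertible on each $\g^1_n$. The subalgebra generated by $\g^1$ is a nonzero graded ideal, so it is $\g$. Let $\fk^s$ be generated by the $\g^1_n$ with $|n|\le s$. Then $\g=\cup_s\fk^s$. For large $s$ we have $h\in\fk^s$. In that case $\fk^s$ is perfect, and none of its proper ideals contains $h$. If one of these $\fk^s$ has no nonzero finite dimensional graded quotient, we take $\mathfrak p=\fk=\fk^s$.

Otherwise each of them has a finite dimensional graded simple quotient $\fs^s$, which is simple by Lemma \ref{oneside}. The semisimple quotient of the even part of $\fs^s$ inherits the grading, and it has a Cartan subalgebra in degree zero. So its rank is at most $\dim\g_0$. By Lemma \ref{known}(1), there is an integer $c$ with $\dim\fs^s\le c$ for all large $s$. Take $c+1$ nonzero homogeneous elements of $\g$ of distinct degrees. For large $s$, each of them generates an ideal of $\fk^s$ that contains $h$. So all of them have nonzero images in $\fs^s$, a contradiction.
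\end{proof}

\begin{theorem}\label{fg}
A graded simple Lie superalgebra of linear growth is finitely generated.
\end{theorem}
\begin{proof}
We may assume that $\dim\g=\infty$. Let $\mathfrak p\subset\fk$ be as in Lemma \ref{perfect}, with $\fk$ generated in degrees between $-d$ and $d$. If $X$ is an infinite dimensional graded $\fk$ module generated by a homogeneous vector, then Lemma \ref{window}(4) gives
$$\sum_{|i|\le n}\dim X_i\ge n/d-O(1).$$
By linear growth, $\g$ has no infinite ascending chain of graded $\fk$ submodules whose successive quotients are of this kind. So there is a finitely generated graded $\fk$ submodule $Y\subset\g$ such that $\g/Y$ is a sum of finite dimensional graded submodules. By Lemma \ref{perfect}, $[\mathfrak p,\g]\subset Y$.

The subalgebra $\fb$ generated by $\fk$ and $Y$ is finitely generated, and $\mathfrak p\subset\fb^{(1)}$ in the notation \eqref{filt}. Since $\mathfrak p$ is perfect, it lies in the graded ideal $\cap_j\fb^{(j)}$. Hence $\fb=\g$.
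\end{proof}

From now on $\g$ is graded simple, two-sided and of linear growth.

\begin{lemma}\label{conf}
There are a finite $\Z/N\Z$-graded Lie conformal superalgebra $R'$, free over $\bC[\partial]$ and without nonzero proper graded ideals, and a graded epimorphism $\cL(R')\to\g$ whose kernel is the center.
\end{lemma}
\begin{proof}
By Theorem \ref{fg}, all parts of Theorem \ref{mod} apply to the adjoint module. Let $L=\oplus_nV_{\bar n}\otimes t^n$ be the resulting polynomial module, and let $\rho$ be the representation of $\g$ on $L$, which is faithful. Write $a(n)=a\otimes t^n$. There is $n_0$ such that the realization of $\g$ as a subquotient identifies $\g_n$ with $L_n$ for $|n|\ge n_0$.

Call $(m,n)$ {\em admissible} if $|m|,|n|,|m+n|\ge n_0$. Fix two residue classes and homogeneous vectors $a\in V_{\bar m}$, $b\in V_{\bar n}$. For admissible pairs in these classes, the bracket of $\g$ has the form
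$$[a(m),b(n)]=c_{a,b}(m,n)\otimes t^{m+n},\qquad c_{a,b}(m,n)\in V_{\bar m+\bar n}.$$
By Theorem \ref{mod}(c), there is $D$ such that for each fixed $m$ the function $c_{a,b}(m,n)$ is a polynomial in $n$ of degree at most $D$. By skew-symmetry, it is also a polynomial in $m$ for each fixed $n$. Interpolation at $D+1$ values of $n$ gives a polynomial in $(m,n)$ that agrees with $c_{a,b}$ outside finitely many values of $m$. Polynomiality in $m$ removes these exceptions. So $c_{a,b}$ is a polynomial in two variables.

Put $R=\bC[\partial]\otimes(\oplus_{\bar n}V_{\bar n})$ and
$$[a_\lambda b]=c_{a,b}(\lambda,-\lambda-\partial),$$
and extend this bracket to $R$ by the rules for $\partial$. Skew-symmetry and the Jacobi identity for $R$ are polynomial identities. The corresponding identities in $\g$ show that they hold on a Zariski dense set of integer points. So $R$ is a $\Z/N\Z$-graded Lie conformal superalgebra, and $L=\cL(R)$ becomes a Lie superalgebra. For $|m|\ge n_0$ and $x\in\g_m=L_m$ we have
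\begin{equation}\label{rhoad}
\rho(x)=\ad_Lx,
\end{equation}
because both sides are given by polynomials that agree at almost all integers.

We next recover the components of small degree. The spaces
$$H_k=\bigcap_{s\in\N}\ \sum_{|m|\ge s}[\g_m,\g_{k-m}]\subset\g_k$$
form a graded ideal of $\g$. Since $\rho$ is faithful, some $c_{a,b}$ is nonzero. So for a suitable large $k$ all the sums above are nonzero, and $H_k\ne0$ because $\dim\g_k<\infty$. Therefore $H_k=\g_k$ for all $k$. In $L$, polynomiality gives $\sum_{|m|\ge s}[L_m,L_{k-m}]=[L,L]_k$ for every $s$. With \eqref{rhoad} we obtain
$$\g\cong\rho(\g)=\ad_L[L,L].$$

Let $R'\subset R$ be the $\bC[\partial]$-span of the coefficients of all $\lambda$-brackets. The natural map $\cL(R')\to L$ has image $[L,L]$. So we get a graded epimorphism $\pi:\cL(R')\to\g$. For $|k|\ge n_0$,
$$\dim\cL(R')_k=\rk R'_{\bar k}\le\rk R_{\bar k}=\dim\g_k .$$
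Hence $R'$ has full rank in $R$, and $\ker\pi$ is finite dimensional. If $z\in\ker\pi$ and $b\in R'$ are homogeneous, then $[z,b(n)]=0$ for almost all $n$, hence for all $n$. So $\ker\pi$ is central. It is the whole center, because $\g$ has no center.

Finally let $P$ be a nonzero graded ideal of $R'$. The image of $\cL(P)$ in $\cL(R')$ is an infinite dimensional graded ideal, so $\pi$ maps it onto $\g$. Thus $P$ has full rank, and $p(\partial)R\subset P$ for some monic polynomial $p$. For $a,b\in R$ we get
$$p(-\lambda)p(\lambda+\partial)[a_\lambda b]=[p(\partial)a_\lambda\,p(\partial)b]\in P[\lambda].$$
The first two factors form a polynomial in $\lambda$ with leading coefficient $\pm1$, which acts injectively on $(R/P)[\lambda]$. So $[a_\lambda b]\in P[\lambda]$, and $P=R'$.
\end{proof}

\begin{lemma}\label{simple}
There is a finite simple Lie conformal superalgebra $\bar R$, graded by a finite cyclic group, such that $\g$ is isomorphic to the quotient of $\cL(\bar R)$ by its center.
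\end{lemma}
\begin{proof}
Let $R'$ be as in Lemma \ref{conf}. It is not abelian, so it equals its derived algebra. Let $\zeta$ be a primitive $N$-th root of unity, and let $\gamma$ be the automorphism of $R'$ that acts on $R'_{\bar n}$ by $\zeta^n$. Since $R'$ is a noetherian $\bC[\partial]$ module, it has a maximal ideal $P$, and $\bar R=R'/P$ is simple.

Let $P,\gamma P,\dots,\gamma^{e-1}P$ be the distinct translates of $P$. Their intersection is a proper graded ideal, hence zero. The iterated bracket of all but one of them lies in each of those used, and it maps onto the quotient by the remaining one. Hence
$$R'\cong\bigoplus_{j=0}^{e-1}R'/\gamma^jP,$$
and $\gamma$ permutes the summands cyclically. It follows that the projection maps $R'_{\bar n}$ bijectively onto the $\zeta^{en}$-eigenspace of $\gamma^e$ in $\bar R$. These eigenspaces form a $\Z/(N/e)\Z$-grading of $\bar R$, and $\cL(R')\cong\cL(\bar R)$.
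\end{proof}

The last lemma identifies the case of currents. It also shows that all the algebras in Theorem \ref{main}(b) and (d) do occur.

\begin{lemma}\label{last}
Let $R$ be a finite simple Lie conformal superalgebra with a $\Z/N\Z$-grading.

{\rm (1)} The quotient of $\cL(R)$ by its center is graded simple and bounded.

{\rm (2)} If $R=\Cur\fs$, then $\cL(R)$ is a twisted loop algebra of $\fs$, and its center is zero.
\end{lemma}
\begin{proof}
(1) The torsion of $R$ is central, so $R$ is free. Hence $\cL(R)$ is nonzero and bounded. It is perfect because $R$ is. Suppose that a graded ideal $H$ contains a noncentral element $a(m)$. Then $c=[a_{\,m}\,b]\ne0$ for some homogeneous $b$, and all $c(k)$ lie in $H$. By \eqref{LR} and interpolation, the homogeneous elements $c$ with all $c(k)\in H$ span an ideal of $R$. So $H=\cL(R)$.

(2) An automorphism of $\Cur\fs$ is given by an invertible polynomial matrix $\gamma(\partial)$ with $[\gamma(x)a,\gamma(y)b]=\gamma(x+y)[a,b]$ for $a,b\in\fs$. So $\gamma(0)$ is an automorphism of $\fs$, and $\gamma(0)^{-1}\gamma(y)$ is even and commutes with $\ad\fs$. It is therefore a scalar polynomial without zeros, equal to $1$ at $y=0$. Thus $\gamma$ is constant. Hence the grading of $R$ comes from a grading of $\fs$, and $\cL(R)=\oplus_n\fs_{\bar n}\otimes t^n$.
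\end{proof}

Lemma \ref{oneside} proves Theorem \ref{main} when $\g$ is not two-sided. In the two-sided case the theorem follows from Lemmas \ref{simple}, \ref{known}(3) and \ref{last}(2).

\end{document}
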